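# Berends–Giele recursion for the most general inverse KLT matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** The local corrections to the Berends–Giele recursion of the bi-adjoint cubic scalar theory that preserve the rank $(n-3)!$ of its amplitudes are classified, at every multiplicity and to all orders in derivatives. They are labeled by two constants and an element of the Grothendieck–Teichmüller Lie algebra, and their vertices follow from a finite algorithm at each order. This solves the minimal-rank KLT bootstrap. It proves that both color orderings obey string monodromy relations, and it establishes the hybrid decomposition and the four-point formula conjectured by Chen, Elvang and Herderschee. The theories that obey the BCJ relations in both orderings form a group under the double copy, which is shown to be the Grothendieck–Teichmüller group.

## 1. Introduction

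The $n$-point amplitudes $m(P|Q)$ of the bi-adjoint cubic scalar theory form a matrix of rank $(n-3)!$, and inverting a block of that size gives a field-theory KLT matrix [1]. Mafra [2] computed these amplitudes by a Berends–Giele recursion and identified its currents with the entries of the inverse KLT matrix (see also [3]).

Adding arbitrary single-trace local interactions turns that recursion into

$$s_P\varphi_P=\sum_{XY=P}[\varphi_X,\varphi_Y]+\sum_{p\ge3}\ \sum_{P_1\cdots P_p=P}V_p(\varphi_{P_1},\dots,\varphi_{P_p}),\qquad \varphi_i=x_i. \tag{1.1}$$

The $x_i$ are generators of the second color group. The vertex $V_p$ is a sum of products of its arguments in any order, with coefficients that are power series in $k_{P_a}\cdot k_{P_b}$, $a\neq b$. The amplitude $\mathcal M(P|Q)$ is the coefficient of the word $x^Q$ in $s_P\varphi_P$ at $s_P=0$. We call such a family of amplitudes a *theory*. The KLT bootstrap [4] asks for all theories of *minimal rank*, that is, of rank $(n-3)!$ for every $n$. Each of them defines a KLT matrix and hence a double copy.

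String theory supplies examples, among them the inverse string KLT kernel [5] and the disk integrals $Z_\alpha$. A recursion of the form (1.1) for the latter was proposed in [6], and their expansion has been organized by multiple zeta values [7] and by the Drinfeld associator [8,9].

The general problem was studied order by order, through six points, by Chen, Elvang and Herderschee [10,11]. They constrained the four-point amplitude through 10 derivatives, and through 36 derivatives when one ordering obeys the Kleiss–Kuijf (KK) and BCJ relations [12]. On this evidence they proposed that monodromy relations always emerge, that every solution is a double copy of two such "hybrid" theories, and that the four-point amplitude has a specific closed form. For the related problem with maximal supersymmetry [13], the four-point constraints have recently been derived to all orders [14]; see also [15] on all-multiplicity completions.

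In this paper the bootstrap is solved. Recall that the Grothendieck–Teichmüller Lie algebra $\mathfrak{grt}_1$ [16] consists, by Furusho's theorem [17], of the Lie series $\psi(y,z)$ with terms of degree at least three that obey the pentagon equation

$$\psi(e_{23},e_{34})-\psi(e_{13}+e_{23},e_{34})+\psi(e_{12}+e_{13},e_{24}+e_{34})-\psi(e_{12},e_{23}+e_{24})+\psi(e_{12},e_{23})=0, \tag{1.2}$$

where the $e_{ij}$ satisfy the braid relations (3.1). Section 3 associates amplitudes $M_\psi$ with each $\psi$ through a Berends–Giele recursion. Section 4 then proves the main result, in which $\star$ is the field-theory double copy.

*The theories of minimal rank are exactly*

$$\mathcal M=Z_{\alpha_L}\star\exp_\star(M_\psi)\star Z_{\alpha_R}^{T},\qquad \alpha_L,\alpha_R\in\mathbb C,\quad\psi\in\mathfrak{grt}_1. \tag{1.3}$$

*The theory determines $\alpha_L^2$ and $\alpha_R^2$, and once their square roots are chosen it determines $\psi$.*

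The three proposals of [10,11] follow from (1.3). The proof uses the rank condition at all multiplicities. It does not decide whether six points already suffice to fix the four-point amplitude.

Several tools come from earlier work. The operator $\partial$ below extends the contact-term map of [3], and the pair $(\partial,b)$ is a structure of the type used for color-kinematics duality in [18]. The braid model is Tamarkin's [19]. The appearance of $\mathfrak{grt}_1$ as a deformation cohomology is familiar from operad theory [20]. The new step is to show that the rank condition leads to this cohomology.

### 1.1. On notation

Capital letters $A,B,P,Q,X,Y$ are words without repeated letters, and deconcatenation sums run over non-empty words. The last leg of an amplitude, called the *root*, is suppressed. Thus $P$ and $Q$ order a set $I$ of $n-1$ labels.

The $s_{ij}=2k_i\cdot k_j$ are independent variables, with no Gram constraints. They generate a polynomial ring $R_I$ over $\mathbb C$. We put $s_J=\sum_{i<j\in J}s_{ij}$, and *on shell* means $s_I=0$. An amplitude has *weight* $w$ if it is homogeneous of degree $w+2-|I|$ in the $s_{ij}$. All expansions in the weight are formal.

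A matrix $\mathcal M_I$ is identified with $\sum_{P,Q}\mathcal M(P|Q)\,t^P\otimes x^Q$, where the $t^i$ are generators of the first color group. Its rows $\mathcal M(P|\cdot)$ are polynomials in the $x_i$.

## 2. Review of double-color-ordered amplitudes

### 2.1. The cubic theory

Let $\phi_P=\sum_Q\phi_{P|Q}x^Q$ solve (1.1) with all $V_p=0$, and let $m$ denote its amplitudes. The matrix $\phi_{P|Q}$ is symmetric, and $\Phi=\sum_P\phi_Pt^P$ is a Lie series in both sets of generators. Moreover [2,3]

$$\phi_{1A|1B}=S^{-1}[A|B]_1, \tag{2.1}$$

where the KLT matrix $S$ has polynomial entries.

We write $K$ for the span of the rows of $m$ over the on-shell rational functions. It has dimension $(n-3)!$ and is the space of solutions of the KK and BCJ relations [1,12]. The KK relations say that a row is a Lie polynomial.

### 2.2. Locality and factorization

For $J\subset I$ with $2\le|J|<|I|$, let $I/J$ be obtained by replacing $J$ with one label $*$, with $s_{i*}=\sum_{j\in J}s_{ij}$. Let $\circ$ denote substitution for the generators labeled by $*$.

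A family of rational amplitudes $\mathcal M=m+\sum_{w\ge1}\mathcal M^{(w)}$, covariant under relabeling, is a theory if and only if its only singularities are simple poles with

$$\operatorname*{Res}_{s_J=0}\mathcal M_I=\mathcal M_{I/J}\circ\mathcal M_J. \tag{2.2}$$

Indeed, the $s_J$ are pairwise non-proportional on shell, and a tree containing the propagator $1/s_J$ is a pair of smaller trees. So (1.1) implies (2.2).

Conversely, suppose that $V_3,\dots,V_{p-1}$ reproduce the amplitudes with $|I|<p$. By (2.2), the amplitude they produce for the ordering $12\dots p$ differs from $\mathcal M(12\dots p|\cdot)$ by a function without poles, hence by a polynomial. Eliminate $s_{1p}$ from this polynomial and take the result as $V_p$.

In particular, the Lagrangian models of [4,10,11] are theories, and so is the transpose of a theory. We do not assume that the amplitudes are independent of the choice of root. For the solutions (1.3) this is proved in appendix B.

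### 2.3. Disk integrals and the double copy

The disk integrals are

$$Z_\alpha(P|Q)=\alpha^{n-3}\!\!\int\limits_{0=z_{p_1}<\dots<z_{p_{n-1}}=1}\!\!\frac{dz_{p_2}\cdots dz_{p_{n-2}}\ \prod_{i<j}|z_i-z_j|^{\alpha s_{ij}}}{(z_{q_2}-z_{q_1})\cdots(z_{q_{n-1}}-z_{q_{n-2}})}. \tag{2.3}$$

We use the following standard facts [21]. Their rows lie in $K$, and $Z_0=m$. The coefficient of $\alpha^w$ is a rational function of weight $w$. It has at most simple poles in the $s_J$, which arise where the points in $J$ collide.

Near such a collision, put $z_j=z_*+\varepsilon y_j$. There is a pole only if $J$ is consecutive in both $P$ and $Q$. The integrand then becomes $\alpha\,\varepsilon^{\alpha s_J-1}d\varepsilon$ times the integrands for $I/J$ and $J$. This gives (2.2), so $Z_\alpha$ is a theory.

If $\mathcal M$ has rows in $K$ and $\mathcal N$ has columns in $K$, write $\mathcal M=a\,m$ and $\mathcal N=m\,c$. Their double copy is

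$$\mathcal M\star\mathcal N=a\,m\,c. \tag{2.4}$$

This does not depend on the choice of the matrices $a$ and $c$, and it equals the usual KLT sum over BCJ bases. It is associative and has unit $m$. As expected from the KLT relations, the double copy of two theories is a theory. A proof is included in appendix B.

## 3. Berends–Giele recursions compatible with the BCJ relations

This section determines all first-order corrections whose rows lie in $K$.

### 3.1. Currents from infinitesimal braids

Let $\mathfrak t_I$ be the Lie algebra with generators $e_{ij}=e_{ji}$, for $i\neq j$ in $I$, and relations

$$[e_{ij},e_{kl}]=0,\qquad[e_{ij},e_{ik}+e_{jk}]=0\qquad(\text{distinct labels}). \tag{3.1}$$

Its commutator subalgebra is denoted $\mathfrak t'_I$, and its center is spanned by $e_I=\sum_{i<j}e_{ij}$. For disjoint sets $J,L$ we write $e_{J,L}=\sum_{j\in J,\,l\in L}e_{jl}$.

Introduce anticommuting variables $\theta_i$ and put

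$$\mathcal E_I=\Lambda\mathfrak t_I\otimes R_I\,\prod_{i\in I}\theta_i .$$

Juxtaposition means the exterior product, and rational coefficients are allowed for currents. An element with $q$ factors from $\mathfrak t_I$ has *ghost number* $|I|-q$.

Define $s:\mathfrak t_I\to R_I$ by $s(e_{ij})=s_{ij}$ and $s(\mathfrak t_I')=0$. The Chevalley–Eilenberg differential $\partial$ is $R_I$-linear, vanishes for $q=0$, and is fixed by

$$\partial(\xi f)+\xi\,\partial f=s(\xi)f-\mathrm{ad}_\xi f,\qquad\xi\in\mathfrak t_I. \tag{3.2}$$

Let $b$ be left multiplication by $e_I$ on $\mathcal E_I$. Then

$$\partial^2=0,\qquad b^2=0,\qquad\partial b+b\partial=s_I. \tag{3.3}$$

For $u\in\Lambda^q\mathfrak t_p\otimes R_p$ and $f_a\in\mathcal E_{I_a}$ with disjoint $I_a$, define $u(f_1,\dots,f_p)=\hat u\,f_1\cdots f_p$. Here $\hat u$ results from $e_{ac}\to e_{I_a,I_c}$ and the same replacement for $s_{ac}$. The $e_{I_a,I_c}$ commute with every $\mathfrak t_{I_d}$, and $e_I=\sum_{a<c}e_{I_a,I_c}+\sum_ae_{I_a}$. Therefore both $O=\partial$ and $O=b$ obey

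$$O\,u(f_1,\dots,f_p)=(Ou)(f_1,\dots,f_p)+\sum_a(-1)^{q+|f_1|+\dots+|f_{a-1}|}\,u(\dots,Of_a,\dots), \tag{3.4}$$

where $|f|$ is the ghost number. Taking $u=1$ shows that $\partial$ is a derivation of the product.

Let $\partial_0$ be $\partial$ at $s_{ij}=0$. Let $\mathcal P_I\subset\mathcal E_I$ consist of the elements that contain no commutators and are annihilated by $\partial_0$. This subspace is preserved by $\partial$, by $b$ and by insertions.

The homology of $\mathfrak t_I$ is the Gerstenhaber operad [19, section 4]. In our notation this is the following pair of statements.

- The inclusion $\mathcal P_I\subset\mathcal E_I$ induces an isomorphism on $\partial_0$-homology.
- The rules
$$x_i=\theta_i,\qquad[\Gamma_1,\Gamma_2]=b(\Gamma_1\Gamma_2) \tag{3.5}$$
identify the ghost-number-$j$ part of $\mathcal P_I$ with the multilinear part of $\Lambda^j\mathrm{Lie}\otimes R_I$. Here $\mathrm{Lie}$ is the free Lie algebra on the $x_i$.

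In particular $\mathcal P_I$ has nothing in ghost number zero, so $b$ annihilates Lie polynomials.

The recursion of [2] now reads $s_P\phi_P=b\sum_{XY=P}\phi_X\phi_Y$, and it implies

$$b\Phi=0,\qquad\partial\Phi=\Phi\Phi. \tag{3.6}$$

To prove the second equation, assume it for words shorter than $P$. Then $\partial(\Phi\Phi)_P=0$, and (3.3) gives $\partial\phi_P=(\Phi\Phi)_P$.

### 3.2. The BCJ relations

As in [3], the BCJ relations can be written as

$$K=\{\text{Lie polynomials }\Gamma:\ \partial\Gamma=0\text{ on shell}\}. \tag{3.7}$$

We also need a refinement: *a vector in $K$ with polynomial entries is a polynomial combination of rows of $m$.*

By (3.6), the rows of $m$ are closed on shell. Conversely, let $\Gamma$ be a Lie polynomial with coefficients in $R_I$ that is closed on shell. A multilinear Lie polynomial is fixed by the coefficients of the words starting with $1$. Hence (2.1) gives $\Gamma=\sum_Ac_A\phi_{1A}$ with polynomials $c_A$.

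For $j\ne1$, the part of $\partial\Gamma$ in which $x_j$ is a separate factor equals $\sum_Bc_{Bj}\,\phi_{1B}\,\theta_j$. The $\phi_{1B}$ remain linearly independent on shell, since $s_I=0$ does not constrain the variables they depend on. So $s_I$ divides every $c_A$, and

$$\Gamma=\sum_A\frac{c_A}{s_I}\,s_I\phi_{1A}.$$

This proves the refinement, and clearing denominators proves (3.7).

### 3.3. First-order corrections

A *first-order amplitude* is a relabeling-covariant family $\mathcal X$ of weight $w\ge1$ whose only singularities are simple poles with

$$\operatorname*{Res}_{s_J=0}\mathcal X_I=\mathcal X_{I/J}\circ m_J+m_{I/J}\circ\mathcal X_J. \tag{3.8}$$

We need two versions. For $r=1$ the rows are labeled by words $t^P$, as before. For $r=2$ they are labeled by pairs $t^{P_1}\otimes t^{P_2}$ of non-empty words, and the generators $t^i$ of $m_{I/J}$ in the last term act as $t^i\otimes1+1\otimes t^i$.

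For $r=2$ we set $\Phi=\Phi_1+\Phi_2$, with one copy of the solution in each tensor factor. The two copies anticommute, so (3.6) still holds. In both cases define

$$\nabla\chi=\partial\chi-\Phi\chi+(-1)^{|\chi|}\chi\Phi,\qquad\square=\nabla b+b\nabla. \tag{3.9}$$

Then $\nabla^2=0$, and $\square$ commutes with $\nabla$ and $b$. The operator $\square$ is $s_I$ plus terms with shorter currents. On Lie-valued $\chi$ it is $s_I\chi-b(\Phi\chi+\chi\Phi)$, which is the linearization of the cubic recursion.

A *local operator* is a finite family of elements $u_p\in\Lambda\mathfrak t_p\otimes R_p$ with $p\geq2$, evaluated as $u(\Phi)=\sum_pu_p(\Phi,\dots,\Phi)$. For $r=2$ it has components $u_{a,c}$ with $a,c\ge1$ and $p=a+c$, evaluated on $a$ copies of $\Phi_1$ followed by $c$ copies of $\Phi_2$. Its ghost number is $p-q$. Its *degree* counts each $e_{ij}$ and each $s_{ij}$ once.

Equations (3.4) and (3.6) give $b\,u(\Phi)=(bu)(\Phi)$ and $\nabla u(\Phi)=(Du)(\Phi)$, where

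$$D=\partial-(-1)^q\delta,\qquad\delta=\sum_{k=0}^{p+1}(-1)^kd_k. \tag{3.10}$$

For $1\le k\le p$, the map $d_k$ splits the label $k$ into consecutive labels $k,k'$, with $e_{ik}\to e_{ik}+e_{ik'}$ and likewise for $s_{ik}$. The maps $d_0$ and $d_{p+1}$ add an unused label at the beginning and at the end. For $r=2$ one has $\delta=\delta_1+(-1)^a\delta_2$, with one such sum for each word.

The $d_k$ obey the cosimplicial identities and commute with $\partial$, so $D^2=0$. The operator

$$H=Db+bD=s_{12\dots p}+(\text{terms that raise }p) \tag{3.11}$$

is injective and commutes with $D$ and $b$. It satisfies $\square\,u(\Phi)=(Hu)(\Phi)$.

Given a local operator $V$, solve $\square\chi=V(\Phi)$ recursively, with no single-particle terms. Let $\mathrm{Amp}(V)$ be the on-shell value of $s_I\chi_I$. The subtraction argument of section 2.2 applies to trees with one marked vertex, and the two terms of (3.8) correspond to the two sides of the propagator on which that vertex can lie. So the Lie-valued first-order amplitudes of weight $w$ are exactly the $\mathrm{Amp}(V)$ with $V\in\mathcal P$ of ghost number one and degree $w+1$.

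Two properties reduce the BCJ relations to a local problem:

$$\mathrm{Amp}(DV)=\partial\,\mathrm{Amp}(V),\qquad\qquad\mathrm{Amp}(V)=0\iff V=Hu. \tag{3.12}$$

In the second, $u$ is a local operator that lies in $\mathcal P$ if $V$ does.

For the first property, note that $\nabla\chi$ solves the equation with source $DV$. It differs from $\partial\chi$ by products of shorter currents, which have no pole in $s_I$.

For the second, if $V=Hu$ then $\chi=u(\Phi)$, which again has no such pole. Conversely, if $\mathrm{Amp}(V)=0$, the components of $V$ with the smallest $p$ vanish on shell and so have the form $s_{1\dots p}u_p$. Subtract $Hu_p$ and repeat. This terminates, because $p$ is at most the degree plus the ghost number.

By (3.7) and (3.12), the rows of $\mathrm{Amp}(V)$ lie in $K$ exactly when $DV=Hu$ for some $u\in\mathcal P$. In that case $HDu=0$. Also $bV=0$, so $HV=bDV=Hbu$. Since $H$ is injective,

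$$V=bu,\qquad Du=0. \tag{3.13}$$

Conversely, (3.13) implies $DV=Hu$, so $u$ is determined by $V$. The amplitude vanishes exactly when $V=Hv=bDv$ for some $v\in\mathcal P$ of ghost number one, that is, when $u=Dv$.

We conclude that *the first-order amplitudes of weight $w$ with rows in $K$ form the cohomology of $D$ on $\mathcal P$, in ghost number two and degree $w$.*

### 3.4. Vertices from the pentagon equation

This cohomology is computed in appendix A, with the following result.

**(a)** For $r=1$ it is the space of degree-$w$ solutions of (1.2) in $\mathfrak t_3'$. This is zero for $w=1$, is spanned by $[y,z]$ for $w=2$, and is the degree-$w$ part of $\mathfrak{grt}_1$ for $w\ge3$.

**(b)** For $r=2$ it vanishes unless $w=2$.

The class of $\psi$ is represented by any $u\in\mathcal P$ with $\psi(e_{12},e_{23})=u+D\nu$ for some $\nu\in\mathcal E$. In components,

$$\psi(e_{12},e_{23})=u_3+\partial\nu_3,\qquad(-1)^{p-1}\delta\nu_p=u_{p+1}+\partial\nu_{p+1}. \tag{3.14}$$

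These finite linear systems can be solved one after another, because $\mathcal E/\mathcal P$ has no $\partial$-homology (appendix A). The last non-zero $u_p$ has $p\le w+2$. With $V_p=bu_p$, the amplitudes $M_\psi$ follow from the recursion

$$s_P\chi_P=\sum_{XY=P}\big([\phi_X,\chi_Y]+[\chi_X,\phi_Y]\big)+\sum_{p=3}^{w+2}\ \sum_{P_1\cdots P_p=P}V_p(\phi_{P_1},\dots,\phi_{P_p}), \tag{3.15}$$

where $\chi_i=0$ and $M_\psi(P|\cdot)=s_P\chi_P|_{s_P=0}$.

For example, $\psi=[y,z]$ gives

$$\nu_3=-e_{12}e_{23},\qquad u_3=s_{12}e_{23}-s_{23}e_{12},\qquad u_4=-e_{12}e_{34}-e_{13}e_{24}.$$

By (3.5) the vertices are

$$\begin{aligned}V_3&=-s_{12}[x_1,[x_2,x_3]]-s_{23}[[x_1,x_2],x_3]\equiv-\kappa,\\V_4&=[[x_1,x_3],[x_2,x_4]]-[[x_1,x_2],[x_3,x_4]].\end{aligned} \tag{3.16}$$

These are the $\zeta_2$ vertices found in [6] by matching an ansatz to disk integrals. Denote their amplitudes by $M_2$.

On shell, $\kappa=-\sum s_{ik}\,x_ix_jx_k$, summed over the permutations of $123$. It is therefore totally symmetric, and it equals $s_{12}s_{23}\,m(123|\cdot)$. Statement (a) and the four-point integral now give

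$$Z_\alpha=m+\zeta_2\alpha^2M_2+O(\alpha^3)$$

at all multiplicities.

It remains to describe an amplitude $\mathcal Y$ with $r=w=2$ and rows in $K$. At $|I|=3$ it has no poles and is linear, so covariance gives

$$\mathcal Y(ij\otimes k)=\lambda\kappa,\qquad\mathcal Y(k\otimes ij)=\lambda'\kappa. \tag{3.17}$$

*The constants $\lambda$ and $\lambda'$ determine $\mathcal Y$.* If both vanish, the first non-zero $\mathcal Y_I$ is a polynomial of degree $4-|I|$ with $|I|\ge4$, and hence a constant. But $K$ contains no non-zero constant vector for $|I|\ge3$, because the coefficients in the BCJ relation

$$\sum_{j=2}^{n-1}(s_{12}+\dots+s_{1j})\,\Gamma(2,\dots,j,1,j+1,\dots,n-1)=0 \tag{3.18}$$

are linearly independent.

## 4. The most general inverse KLT matrix

### 4.1. Rigidity of the KK and BCJ relations

Suppose that two theories of minimal rank agree below weight $w$. By (2.2), their difference $\mathcal X$ at weight $w$ is a first-order amplitude.

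Split each matrix into blocks $\left(\begin{smallmatrix}N_1&N_2\\N_3&N_4\end{smallmatrix}\right)$, where $N_1$ has size $(n-3)!$ and is invertible at weight zero. Minimal rank means $N_4=N_3N_1^{-1}N_2$. The difference $\mathcal X$ obeys the linearization of this equation around $m$, which is

$$v^T\mathcal Xv'=0\quad\text{for all null vectors }v,v'\text{ of }m. \tag{4.1}$$

We claim that the first-order amplitudes obeying (4.1) are

$$\mathcal X=\begin{cases}0,&w=1,\\ \lambda_LM_2+\lambda_RM_2^T,&w=2,\\ M_\psi\ \text{ with }\psi\in\mathfrak{grt}_1,&w\ge3,\end{cases} \tag{4.2}$$

and that for $w\ge3$ both the rows and the columns of $M_\psi$ lie in $K$.

The proof treats the violation of the KK or BCJ relations in the first ordering as an amplitude with $r=2$. By (4.1), any linear operation on the first ordering that annihilates $m$ turns $\mathcal X$ into an object with rows in $K$. We must check that this object factorizes.

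*The KK relations.* Let $\Delta$ be the algebra map with $\Delta t^i=t^i\otimes1+1\otimes t^i$, and put $\bar\Delta g=\Delta g-g\otimes1-1\otimes g$. The kernel of $\bar\Delta$ consists of the Lie polynomials. The map $\bar\Delta$ commutes with substituting a Lie polynomial for a letter and with the adjoint action of each $t^i$. Since $m$ is Lie-valued, $\bar\Delta\mathcal X$ obeys (3.8).

By (b), $\bar\Delta\mathcal X=0$ for $w\ne2$. For $w=2$, the symmetry of $\Delta$ forces $\lambda=\lambda'$ in (3.17). The amplitude $\bar\Delta M_2$ has $\lambda=\lambda'=-3$. So after subtracting a multiple of $M_2$ we again have $\bar\Delta\mathcal X=0$.

*The BCJ relations.* Now $\mathcal X$ is Lie-valued in the $t^i$, so $\partial$ can be applied to its first ordering. Call the result $\partial_L\mathcal X$. We view it as having $r=2$ through $\Gamma_1\Gamma_2\mapsto\Gamma_1\otimes\Gamma_2-\Gamma_2\otimes\Gamma_1$.

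For Lie polynomials $\Gamma$ on $I/J$ and $\gamma$ on $J$,

$$\partial(\Gamma\circ\gamma)=(\partial\Gamma)\circ\gamma+\Gamma\circ\partial\gamma, \tag{4.3}$$

where the last term uses the adjoint action on both factors of $\partial\gamma$.

To see this, write $\Gamma$ as a combination of nested adjoint actions on the letter $*$. By (3.5), the adjoint action of the letter $i$ on $\gamma$ is multiplication by the even element $e_{i,J}\theta_i$. On a product $\gamma_1\gamma_2$ the same multiplication acts on both factors, since $e_{i,J}=e_{i,J_1}+e_{i,J_2}$. Equation (4.3) is then the Leibniz rule (3.4).

Since $\partial_Lm=0$, (4.3) shows that $\partial_L\mathcal X$ obeys (3.8). It has weight $w+1$, so by (b) it vanishes for $w\ge2$. For $w=1$ it has the form (3.17), which is symmetric in $i,j$. It is also antisymmetric in $i,j$, because its tensor factors are Lie polynomials. So it vanishes in this case too.

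Thus the columns of $\mathcal X$ lie in $K$, after the subtraction at $w=2$. Applying (a) to $\mathcal X^T$ gives the first two lines of (4.2). For $w\ge3$, the transposed argument shows that the rows also lie in $K$, and (a) gives $\mathcal X=M_\psi$.

Conversely, each amplitude listed in (4.2) is a sum of terms with rows or columns in $K$, so it obeys (4.1). In particular the argument above applies to every $M_\psi$ with $w\geq3$, and its columns lie in $K$. This proves the claim.

### 4.2. The solution to all orders

For $\psi\in\mathfrak{grt}_1$, let $M_\psi$ be the sum of the amplitudes of its homogeneous parts, and put

$$\exp_\star M_\psi=m+M_\psi+\tfrac12M_\psi\star M_\psi+\cdots.$$

This is a theory. To prove it, take commuting parameters $\epsilon_i$ with $\epsilon_i^2=0$. Each $m+\epsilon_iM_\psi$ obeys (2.2), and hence so does

$$(m+\epsilon_1M_\psi)\star\cdots\star(m+\epsilon_NM_\psi)=\exp_\star(\epsilon M_\psi),\qquad\epsilon=\epsilon_1+\dots+\epsilon_N. \tag{4.4}$$

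The powers $1,\epsilon,\dots,\epsilon^N$ are linearly independent and $N$ is arbitrary, so (2.2) holds at each order in $M_\psi$.

It follows that the right-hand side of (1.3) is a theory. It has minimal rank because it has the form $a\,m\,c$ and starts with $m$. Its vertices are obtained by the subtraction of section 2.2, with finitely many at each weight.

Conversely, let $\mathcal M$ have minimal rank. Comparing it with $m$ and using (4.2) gives

$$\mathcal M^{(1)}=0,\qquad\mathcal M^{(2)}=\zeta_2\big(\alpha_L^2M_2+\alpha_R^2M_2^T\big).$$

The two constants are unique, since $M_2$ is Lie-valued in the $x_i$ but not in the $t^i$.

Suppose that $\psi$ has been chosen so that (1.3) holds below some weight $w\ge3$. By (4.2), the difference of the two sides at weight $w$ is $M_{\psi_w}$ for a unique $\psi_w\in\mathfrak{grt}_1$. Adding $\psi_w$ to $\psi$ changes the right-hand side by $M_{\psi_w}$ plus terms of higher weight. Induction on $w$ completes the proof of (1.3).

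### 4.3. Monodromy relations and the four-point amplitude

Equation (1.3) writes $\mathcal M$ as the double copy of $Z_{\alpha_L}\star\exp_\star M_\psi$, whose rows lie in $K$, with $Z^T_{\alpha_R}$, whose columns lie in $K$. This is the hybrid decomposition, eq. (22) of [11]. The hybrid theories of [10] are exactly those with $\alpha_R=0$.

Every linear relation among the rows of $Z_{\alpha_L}$ is inherited by $\mathcal M$. The monodromy relations of the disk integrals [22] therefore give

$$\sum_{j=1}^{n-1}e^{\,i\pi\alpha_L(s_{12}+\dots+s_{1j})}\,\mathcal M(2,\dots,j,1,j+1,\dots,n-1\,|\,Q)=0 \tag{4.5}$$

for all $n$. The $j=1$ term has no phase and has the label $1$ in first position. The second ordering obeys the same relations with $\alpha_R$. If one of the constants vanishes, the corresponding ordering obeys the KK and BCJ relations.

For the four-point amplitude, write $\psi\equiv p_\psi(\mathrm{ad}_y,\mathrm{ad}_z)[y,z]$ modulo brackets of commutators. By (3.2), for $\xi\in\mathfrak t'$ the element $[\eta,\xi]$ is $\partial$-homologous to $s(\eta)\xi$. Hence (3.14) is solved by $u_3=p_\psi(s_{12},s_{23})(s_{12}e_{23}-s_{23}e_{12})$, and

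$$M_\psi(123|\cdot)=-s_{12}s_{23}\,p_\psi(s_{12},s_{23})\,m(123|\cdot). \tag{4.6}$$

As $\psi$ ranges over $\mathfrak{grt}_1$, the series $yz\,p_\psi(y,z)$ ranges over all combinations of $(y+z)^w-y^w-z^w$ with odd $w\ge3$ [16,23].

The four-point disk integral is $m(123|Q)$ times $\Gamma(1+\alpha s_{12})\Gamma(1+\alpha s_{23})/\Gamma(1-\alpha s_{13})$. The part of the logarithm of this factor that is odd in $\alpha$ is a combination of the same polynomials. Its even part follows from the reflection formula. The general four-point amplitude is thus

$$\mathcal M(P|Q)=G_{\alpha_L}(P)\,G_{\alpha_R}(Q)\,\exp\Big(\sum_{w=3,5,\dots}c_w\,(s_{12}^w+s_{13}^w+s_{23}^w)\Big)\,m(P|Q), \tag{4.7}$$

where

$$G_\alpha(ijk)=\sqrt{\frac{h(\alpha s_{ik})}{h(\alpha s_{ij})\,h(\alpha s_{jk})}},\qquad h(z)=\frac{\sin\pi z}{\pi z}.$$

This is the formula proposed in eqs. (23)–(24) of [11]. Every choice of $\alpha_L$, $\alpha_R$ and the $c_w$ extends to all multiplicities.

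### 4.4. The double-copy group

The theories that obey the KK and BCJ relations in both orderings are the $\exp_\star M_\psi$. Appendix C proves that

$$M_{\psi_1}\star M_{\psi_2}-M_{\psi_2}\star M_{\psi_1}=M_{\{\psi_1,\psi_2\}}, \tag{4.8}$$

where $\{\,,\}$ is the Lie bracket of $\mathfrak{grt}_1$. Under the double copy these theories therefore form the group $\mathrm{GRT}_1=\exp\mathfrak{grt}_1$.

By Brown's theorem [24], $\mathfrak{grt}_1$ contains a free Lie algebra on generators $\sigma_3,\sigma_5,\dots$. Their brackets give independent parameters of the KLT matrix that are invisible at four points, for instance $\{\sigma_3,\sigma_5\}$ at weight eight. A proof that these elements generate all of $\mathfrak{grt}_1$ has been announced in [25]. None of the results above depends on it.

## Appendix A. Proof of the cohomology statements

This appendix proves (a) and (b) of section 3.4. For each number of labels, both inclusions

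$$\mathcal P_p\ \subset\ \Lambda\mathfrak t_p\otimes R_p\ \supset\ \Lambda\mathfrak t'_p \tag{A.1}$$

induce isomorphisms on $\partial$-homology. For the first, filter by the degree in the $s_{ij}$ and use the statement about $\partial_0$ in section 3.1. The second is Shapiro's lemma, since $R_p=U(\mathfrak t_p/\mathfrak t_p')$ is induced from the trivial module of $\mathfrak t'_p$.

Both inclusions commute with $\delta$, and in degree $w$ only $0\le q\le w$ occurs. So they also induce isomorphisms on $D$-cohomology, and we may work with $\Lambda\mathfrak t'$.

Together with the maps that delete a label, the $d_k$ make $p\mapsto\mathfrak t'_p$ a cosimplicial vector space. The Eilenberg–Zilber theorem [26] says that the complex of a termwise tensor product of cosimplicial vector spaces is quasi-isomorphic to the tensor product of their complexes.

Now $\mathfrak t'_p=0$ for $p\le2$, and $\Lambda^q\mathfrak t'$ is a direct summand of $(\mathfrak t')^{\otimes q}$. Therefore

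$$H^p(\Lambda^q\mathfrak t',\delta)=0\qquad\text{for }p<3q. \tag{A.2}$$

The same holds for $r=2$ with $p=a+c$. To see this, allow empty words for the moment, so that $\mathfrak t'_{a+c}$ is bicosimplicial. The total complex of a bicosimplicial space is quasi-isomorphic to the complex of its diagonal [26], and taking the diagonal commutes with tensor products. This gives (A.2). The part with $a,c\ge1$ is a direct summand, because $d_0-d_1=0$ on an empty word.

The row $q=0$ is absent in positive degree, and the row $q=1$ is a subcomplex. By (A.2), the rows $q\ge2$ have cohomology only in ghost numbers $p-q\ge2q\ge4$. So the cohomology in ghost number two comes from $q=1$ and $p=3$. It is the kernel of $\delta$ there, since $\mathfrak t_2'=0$.

The algebra $\mathfrak t'_3$ is the commutator subalgebra of the free Lie algebra on any two of the three $e_{ij}$. For $r=1$, the equation $\delta\psi(e_{12},e_{23})=0$ is (1.2). This proves (a).

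For $r=2$, write the $(2,1)$ component as $f(e_{13},e_{23})$. The $(3,1)$ component of the cocycle condition is

$$f(y_2,y_3)-f(y_1+y_2,y_3)+f(y_1,y_2+y_3)-f(y_1,y_2)=0, \tag{A.3}$$

where the $y_i=e_{i4}$ generate a free Lie algebra [19]. Thus $f$ is a 2-cocycle of $\mathrm{Lie}_w(U)$, where $U$ is the cosimplicial space $U^p=\mathrm{span}(y_1,\dots,y_p)$.

The normalized complex of $U$ is concentrated in degree one. Since $\mathrm{Lie}_w(U)$ is a direct summand of $U^{\otimes w}$, its cohomology is concentrated in degree $w$. For $w\ge3$, $f$ is therefore the coboundary of a degree-$w$ Lie polynomial in one variable, and so $f=0$. The $(1,2)$ component vanishes in the same way. Finally, $\mathfrak t'$ has no elements of degree one. This proves (b).

## Appendix B. Factorization of the double copy and crossing symmetry

Let $\mathcal M$ and $\mathcal N$ be theories as in (2.4). Fix an irreducible hypersurface in on-shell kinematic space, and call a function *regular* if it has no pole along it. By section 3.2, after clearing denominators, a regular vector in $K$ is a regular combination of rows of $m$.

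If the hypersurface is not of the form $s_J=0$, then $a$, $m$ and $c$ can all be taken regular. So $a\,m\,c$ is regular.

At $s_J=0$, write $\mathcal M_{I/J}=a'm_{I/J}$ and $\mathcal M_J=a''m_J$. Extend the entries of $a'\circ a''$ off the hypersurface to a regular matrix $a_1$. By (2.2), $\mathcal M-a_1m$ is regular. It therefore equals $a_2m$ with $a_2$ regular, and $a_2\operatorname{Res}m=0$ on the hypersurface.

Take $a=a_1+a_2$, and construct $c=c_1+c_2$ in the same way. Then $a\,m\,c$ has at most a simple pole, with residue

$$(a'\circ a'')(m_{I/J}\circ m_J)(c'\circ c'')=(\mathcal M\star\mathcal N)_{I/J}\circ(\mathcal M\star\mathcal N)_J. \tag{B.1}$$

So $\mathcal M\star\mathcal N$ is a theory. The argument applies coefficient by coefficient in the weight expansion and in the parameters of (4.4).

Next we show that a theory with rows in $K$ is independent of the choice of root. The argument is a soft limit in the spirit of [27]. The case $n=3$ is immediate. For $n\ge4$, take the $(n+1)$-point amplitude with $P=12\dots n$ and root $0$, and send all $s_{0i}$ to zero along a generic line. Only the cubic vertex in (1.1) gives singular terms:

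$$s_P\varphi_P=[\varphi_{1\dots n-1},x_n]+[x_1,\varphi_{2\dots n}]+O(1),\qquad s_{1\dots n-1}=s_{0n},\quad s_{2\dots n}=s_{01}. \tag{B.2}$$

Fix a cyclic ordering $Q$ of $1,\dots,n$. Let $\mathcal M_{(i)}$ be the $n$-point amplitude with cyclic orderings $12\dots n$ and $Q$, computed with root $i$. Inserting $0$ just after or just before $n$ in $Q$ gives the singular term $\pm\mathcal M_{(n)}/s_{0n}$. Inserting it just after or just before $1$ gives $\mp\mathcal M_{(1)}/s_{01}$.

Vectors in $K$ obey the BCJ relation (3.18) for every choice of moving leg, including $0$. In that relation, the coefficients of the insertions after and before $i$ differ by $s_{0i}$. Its soft limit is therefore $\mathcal M_{(n)}-\mathcal M_{(1)}=0$, and repeating the argument moves the root to any leg.

The definition (2.4) refers only to $m$, which has no preferred leg. Hence all the theories (1.3) are crossing symmetric.

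## Appendix C. The double copy and the Ihara bracket

We use the action of $\mathrm{GRT}_1$ on parenthesized chord diagrams [16,28], in its infinitesimal form. It assigns to $\psi\in\mathfrak{grt}_1$ and to each fully bracketed ordering $\tau$ of $I$ a derivation $\rho_\tau(\psi):\mathfrak t_I\to\mathfrak t_I'$ with three properties.

1. It annihilates $e_J$ for every bracket $J$ of $\tau$.
2. It is unchanged under $(XY)\to(YX)$. It increases by $\mathrm{ad}\,\psi(e_{X,Y},e_{Y,Z})$ under $(XY)Z\to X(YZ)$.
3. The map $\psi\mapsto\rho_\tau(\psi)$ is a Lie algebra homomorphism for the Ihara bracket $\{\psi_1,\psi_2\}=\rho_1\psi_2-\rho_2\psi_1+[\psi_1,\psi_2]$. Here $\rho_i$ is the derivation with $\rho_iy=0$ and $\rho_iz=[z,\psi_i]$.

The first inclusion in (A.1) is a quasi-isomorphism of bounded-below complexes of free $R_I$-modules. It therefore remains one over the on-shell rational functions. By (3.7), the on-shell $\partial$-homology of $\mathcal E_I$ in ghost number one is then $K$.

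The $\rho_\tau$ commute with $\partial$. By property 2 and (3.2) they all induce the same endomorphism $\rho(\psi)$ of $K$. We claim that

$$M_\psi(P|\cdot)=-\rho(\psi)\,m(P|\cdot). \tag{C.1}$$

Write $m(P|\cdot)=\sum_\tau c_\tau$ as a sum over the bracketings of $P$. The term $c_\tau$ is built from the $\theta_i$ by applying $b/s_J$ at each inner bracket and $b$ at the outermost one. It is proportional to the product of the $e_J$, so $\rho_\tau c_\tau=0$.

Fix one bracketing $\tau_0$ and write $\rho_{\tau_0}=\rho_\tau+\mathrm{ad}\,\xi_\tau$. This determines $\xi_\tau\in\mathfrak t'_I$ uniquely, since the center of $\mathfrak t_I$ has degree one. By (3.2), modulo boundaries,

$$\rho_{\tau_0}\,m(P|\cdot)\simeq-\sum_\tau\xi_\tau\,\partial c_\tau. \tag{C.2}$$

By (3.3), on shell $\partial c_\tau$ is a signed sum over the ways of erasing one operator $b/s_J$. The result is a term $c_\sigma$, where $\sigma$ has one ternary bracket $(XYZ)$. Each $\sigma$ arises from two bracketings: $\tau$ containing $(XY)Z$, and $\tau'$ containing $X(YZ)$. Their signs are $\epsilon_\sigma$ and $-\epsilon_\sigma$, where $\epsilon_\sigma$ is the sign of moving an odd symbol from the far left to the front of the factor for $X$.

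Property 2 gives $\xi_\tau-\xi_{\tau'}=\psi(e_{X,Y},e_{Y,Z})$. So the right-hand side of (C.2) is

$$-\sum_\sigma\epsilon_\sigma\,\psi(e_{X,Y},e_{Y,Z})\,c_\sigma=-\mathrm{Amp}(b\psi). \tag{C.3}$$

For the last equality, note that the solution of $\square\chi=(b\psi)(\Phi)$ has $b\chi=0$. It therefore obeys

$$s_P\chi_P=b\big(\Phi\chi+\chi\Phi+\psi(\Phi,\Phi,\Phi)\big)_P,$$

whose tree expansion is the sum in (C.3).

Finally, $\psi=u+D\nu$ and $bD\nu=H\nu-Db\nu$. By (3.12),

$$\mathrm{Amp}(b\psi)=M_\psi-\partial\,\mathrm{Amp}(b\nu),$$

which proves (C.1).

It follows that the rows of $M_{\psi_1}\star M_{\psi_2}$ are $\rho(\psi_2)\rho(\psi_1)\,m(P|\cdot)$. Property 3 then gives (4.8).
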